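\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\pv}{\operatorname{p.v.}\!\int}
\newcommand{\pin}{p_{\rm in}}
\newcommand{\pout}{p_{\rm out}}
\newcommand{\Pin}{P_{\rm in}}
\newcommand{\Pout}{P_{\rm out}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Conservative Kuramoto oscillators on the collisional time scale}
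\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ phase oscillators with random frequencies, mean-field cosine coupling of arbitrary strength, and no noise. We prove that the dynamics has a limit on the collisional time scale $t=N\tau$, for all $\tau\ge0$. The limit is a deterministic measure-preserving evolution of a Poisson cloud of nearly resonant oscillators. It depends on the coupling and on the frequency distribution only through one complex number. The phase diffusion predicted by kinetic theory of Lenard--Balescu type is recovered as $\tau\to0$, but in general it fails at positive $\tau$. The main tool is a large sieve inequality for oscillators driven by a rough field.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the deterministic system
\begin{equation}\label{eq:model}
\frac{d\theta_j}{dt}=\omega_j+\frac{\kappa}{N}\sum_{k\ne j}\cos(\theta_k-\theta_j),\qquad j=1,\dots,N,
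\end{equation}
at times $t=N\tau$, in the limit $N\to\infty$. The frequencies $\omega_j$ are independent with density $g$, the initial phases are independent and uniform on $\T=\R/2\pi\mathbb Z$, and $\kappa\neq0$ is real. This is the Kuramoto--Sakaguchi model \cite{SK} with phase lag $\pi/2$. Cosine coupling arises by averaging from arrays of Josephson junctions \cite{SSW,WS}. We call it conservative because the vector field in \eqref{eq:model} is divergence free.

On bounded time intervals the mean-field limit applies \cite{Lancellotti}. For uniform phases the mean field vanishes, so each oscillator rotates freely. The remaining force is of size $N^{-1/2}$, and it is expected to have an effect of order one at times of order $N$.

Describing a deterministic mean-field system on this \emph{collisional} time scale is an old problem of kinetic theory. The formal answer is the equation of Lenard and Balescu \cite{Lenard,Balescu}. The rigorous results that we know stop well before $t\sim N$, or concern simplified dynamics. Duerinckx \cite{Duerinckx} obtains the collision operator as a correction at short times. Duerinckx and Saint-Raymond \cite{DSR} reach $t=O(N^r)$ for small $r>0$ near equilibrium. Duerinckx and Jabin \cite{DJ} establish the onset of relaxation for systems of point-vortex type and analyze a degenerate regime. Duerinckx and Le Bihan \cite{DLB} derive thermalization from a truncated hierarchy. Recent correlation estimates on fixed time intervals are in \cite{KJ}.

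For phase oscillators, the finite-$N$ fluctuations are listed as an open problem in \cite{Strogatz}. Formal theories are due to Daido \cite{Daido} and to Hildebrand, Buice and Chow \cite{HBC,BC}. The latter predict an effective phase diffusion of order $1/N$. We know of no published result that identifies the limit at $t\sim N$ for a noiseless system of this kind.

Let $\hat g(t)=\int e^{i\omega t}g(\omega)d\omega$, and for $\Im z\le0$ define
\begin{equation}\label{eq:sigma}
m(z)=\frac i2\int_0^\infty \hat g(t)e^{-izt}dt,\qquad \sigma(z)=\frac1\kappa-m(z).
\end{equation}
Thus $\kappa\sigma$ is the dielectric function of the incoherent state. For real $\omega$,
\[
\sigma(\omega)=\frac1\kappa-\frac12\pv\frac{g(\nu)}{\omega-\nu}d\nu-\frac{i\pi}{2}g(\omega).
\]
The quantity of interest is the displacement of a tagged oscillator,
\begin{equation}\label{eq:X}
X^N_1(\tau)=\theta_1(N\tau)-\theta_1(0)-N\omega_1\tau .
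\end{equation}
The Lenard--Balescu argument treats the force as a Gaussian noise with spectral density $g/|\sigma|^2$. It predicts that $X_1^N$ converges to a Brownian motion of variance $\pi g(\omega_1)|\sigma(\omega_1)|^{-2}\tau$.

Theorem \ref{thm:main} shows that $X_1^N$ does converge, on the whole half-line $\tau\ge0$. The limit is a \emph{function of the initial data} of the oscillators whose frequencies are within $O(1/N)$ of $\omega_1$. It is the dynamics of the infinite system
\begin{equation}\label{eq:infinite}
\frac{d\theta_a}{d\tau}=x_a+\frac1{\Re\sigma(\omega_1)}\sum_{b\neq a}\cos(\theta_b-\theta_a),
\end{equation}
where $(x_a)$ is a Poisson process of intensity $g(\omega_1)$. The series diverges, and Remark \ref{rem:meaning} explains the meaning of \eqref{eq:infinite}. Corollary \ref{cor:main} shows that the predicted diffusion is correct as $\tau\to0$ and incorrect in general.

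\begin{remark}
The failure has a simple cause. By time $t$ the tagged oscillator resolves frequencies to precision $1/t$. When $t\sim N$, only $O(1)$ oscillators resonate with it at that precision, so no central limit theorem is available.
\end{remark}

On the slow time scale the order parameter is as rough as white noise, and the Lipschitz constant of the vector field is of order $N$. We replace the resulting Gronwall factor $e^{CN\tau}$ by $N^{C\tau}$. To do so we prove a large sieve inequality for exponential sums with rough amplitudes. Its proof uses Lyons' estimates \cite{Lyons} and Gubinelli's expansion of controlled paths \cite{Gubinelli}.

The stability estimate requires rough path bounds on the order parameter. These follow in turn from stability and concentration of measure, by induction on the length of the time interval. We then compare two systems by splicing their order parameters in frequency. Nonresonant interactions are removed with a corrector, as is customary in averaging \cite{PS}.

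The use of an invariant measure to obtain logarithmic bounds, pay a small power in Gronwall's inequality, and then iterate in time is due to Bourgain \cite{Bourgain94,Bourgain00}. Because we rely on invariance, we do not treat the dissipative sine coupling.

Section \ref{sec:notation} fixes notation and assumptions, and Section \ref{sec:main} states the results. Section \ref{sec:stability} contains the deterministic estimates and Section \ref{sec:equilibrium} the probabilistic ones. The main results are proved in Section \ref{sec:proof}. Section \ref{sec:conclusion} lists open questions, and Appendix \ref{app} collects standard facts.

\section{Notation and Assumptions}\label{sec:notation}

Our results hold under the following assumptions.
\begin{enumerate}[label=A\arabic*)]
\item\label{A1} $\kappa\in\R\setminus\{0\}$, and $g$ is a strictly positive $C^4$ probability density with $|g^{(l)}(\omega)|\le C(1+\omega^2)^{-1}$ for $0\le l\le4$.
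\item\label{A2} The pairs $(\omega_j,\theta_j(0))$ are independent with law $g(\omega)d\omega\,d\theta/2\pi$.
\end{enumerate}

In the proofs we use slow time, put $\xi_j=N\omega_j$, and restore the term $k=j$ in \eqref{eq:model}. This term only adds $\kappa\tau$ to every phase. A \emph{field} is a complex $C^1$ function of time. We say that $u_j=e^{i\theta_j}$ is \emph{driven by} the field $U$ if
\begin{equation}\label{eq:driven}
\dot u_j=i\xi_ju_j+\tfrac i2\big(U+\overline Uu_j^2\big).
\end{equation}
A \emph{system} is a finite family $u=(u_j)_{j\le n}$ driven by $V=\kappa Z$, where $Z=\sum_ju_j$. Its displacements are
\[
X_j(\tau)=\theta_j(\tau)-\theta_j(0)-(\xi_j+\kappa)\tau .
\]
They do not change if all frequencies are shifted by a constant. A system is \emph{in equilibrium} if its frequencies are deterministic and $u(0)$ is uniform on the torus. By Liouville's theorem, $(u(\tau))_{\tau\in\R}$ is then stationary.

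We write $|c|$ for the Euclidean norm of $c\in\mathbb C^n$ and $\|\cdot\|_J$ for the norm of $L^2(J)$.

\begin{definition}
A pair $(g,\kappa)$, with $g\geq0$ not necessarily normalized, is \textbf{regular} with constant $b$ if
\[
|\kappa|+\|g\|_{L^1}+\|\partial_\omega g\|_{L^2}+\int(1+|t|)|\hat g(t)|dt\le b,\qquad \inf_{\Im z\le0}|1-\kappa m(z)|\ge 1/b .
\]
\end{definition}

Under \ref{A1}, $\Im m>0$ on the closed lower half-plane and $m\to0$ at infinity. Hence $(g,\kappa)$ is regular. The constant $b$ is uniform over translates of $g$ and over dilations by factors in $[1,2]$. For a regular pair, the functions $g$, $m$, $1/\sigma$ and $S=g/|\sigma|^2$ are bounded and Lipschitz on $\R$.

\begin{definition}\label{def:adm}
For an interval $\Delta\subset\R$ let $d_N(\Delta)=C_0\big(\sqrt{(|\Delta|\wedge N)\log N}+\log N\big)$. The frequencies $(\xi_j)$ are \textbf{admissible} if $|\xi_j|\le N^5$ and, for every $\Delta$,
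\[
\Big|\#\{j:\xi_j\in\Delta\}-\int_\Delta g(\xi/N)d\xi\Big|\le d_N(\Delta).
\]
A state $u$ is \textbf{generic} if $|\sum_{\xi_j\in\Delta}u_j^2|\le d_N(\Delta)$ for every $\Delta$.
\end{definition}

The constant $C_0$ is fixed and large; see Lemma \ref{lem:typical}. From Section \ref{sec:stability} on, all pairs are regular, all deterministic frequencies are admissible, and $N$ is large. In particular $n\le CN$. Constants $c,C>0$ depend only on $b$ and $C_0$ unless stated otherwise. The symbol $\lesssim$ hides, in addition, a power of $\log N$.

For fields $U,U'$, an interval $J$ and $\xi\in\R$, set
\[
W_J[U](\xi)=\int_JU(s)e^{-i\xi s}ds,\qquad
A_J[U,U'](\xi)=\iint_{s<r,\ s,r\in J}\overline{U(s)}U'(r)e^{-i\xi(r-s)}ds\,dr,
\]
and $A_J[U]=A_J[U,U]$. Primes never denote derivatives. If $J$ is cut into a left part $J^-$ and a right part $J^+$, then
\begin{align}
A_J[U,U']&=A_{J^-}[U,U']+A_{J^+}[U,U']+\overline{W_{J^-}[U]}\,W_{J^+}[U'],\label{eq:chen}\\
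A_J[U,U']+\overline{A_J[U',U]}&=\overline{W_J[U]}\,W_J[U'].\label{eq:swap}
\end{align}
For a dyadic subinterval $K$ of a given interval, $K^\pm$ denote its two halves.

\begin{definition}
Let $\lambda\ge\log N$. A field $U$ is $\lambda$-\textbf{good} on $I$ if, for all $\xi\in\R$ and all intervals $J\subset I$ with $\lambda|J|\le1$,
\[
|W_J[U](\xi)|\le(\lambda|J|)^{1/2},\qquad |A_J[U](\xi)|\le(\lambda|J|)^{4/5}.
\]
\end{definition}

By \eqref{eq:chen}, a field that is $\lambda$-good on two adjacent intervals is $C\lambda$-good on their union. Finally, we define the free field and the linear response operator by
\[
\Psi_t[c](\tau)=\sum_jc_je^{i\xi_j(\tau-t)},\qquad L_tU(\tau)=\frac i2\int_t^\tau N\hat g(N(\tau-s))U(s)ds .
\]
The operators $L_t$ and $(1-\kappa L_t)^{-1}$ have norm at most $C$ on $L^2([t,t'])$ for every $t'>t$; see Appendix \ref{app}.

\section{Main Results and examples}\label{sec:main}

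Let $\mathcal N$ be the space of locally finite point measures on $\R\times\T$, with the vague topology. Let $\mathbf P_\rho$ be the Poisson law with intensity $\rho\,dx\,d\theta/2\pi$. For the solution of \eqref{eq:model}, the configuration seen from the tagged oscillator is
\[
\eta^N(\tau)=\sum_{k\ne1}\delta_{(N(\omega_k-\omega_1),\ \theta_k(N\tau)-\theta_1(N\tau))}.
\]
For a point $a$ of $\eta\in\mathcal N$, let $\eta^a$ be the translate of $\eta+\delta_{(0,0)}-\delta_a$ by $-a$. This is the configuration seen from $a$.

\begin{theorem}\label{thm:main}
For every $\sigma\in\mathbb C$ with $\rho:=-\frac2\pi\Im\sigma>0$ there is a measurable map $X^\sigma:\mathcal N\to C([0,\infty))$, defined $\mathbf P_\rho$-almost everywhere, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Let $T^\sigma_\tau\eta$ be obtained by moving each point $a=(x,\theta)$ of $\eta$ to
\[
\big(x,\ \theta+x\tau+X^\sigma(\eta^a)(\tau)-X^\sigma(\eta)(\tau)\big).
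\]
Then $T^\sigma_\tau$ preserves $\mathbf P_\rho$. For all $\tau,\tau'\geq0$, we have $T^\sigma_{\tau+\tau'}=T^\sigma_{\tau'}T^\sigma_\tau$ almost surely.
\item Assume \ref{A1} and \ref{A2}. Let $\omega$ have density $g$ and, given $\omega$, let $\eta$ have law $\mathbf P_{g(\omega)}$. Then, as $N\to\infty$,
\[
\big(\omega_1,\eta^N(0),X_1^N\big)\Longrightarrow\big(\omega,\eta,X^{\sigma(\omega)}(\eta)\big)\quad\text{in }\R\times\mathcal N\times C([0,\infty)).
\]
The convergence holds jointly with $\eta^N(\tau)\Rightarrow T_\tau^{\sigma(\omega)}\eta$ for any finite set of times $\tau$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\eta$ have law $\mathbf P_\rho$.
\begin{enumerate}[label=(\roman*)]
\item As $\tau\downarrow0$, $\tau^{-1/2}X^\sigma(\eta)(\tau)$ converges in law to a centered Gaussian variable of variance $\pi\rho/|\sigma|^2$.
\item There is an absolute constant $\delta>0$ such that $X^\sigma(\eta)$ is not a Gaussian process when $|\Im\sigma|\le\delta|\Re\sigma|$.
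\end{enumerate}
In particular, under \ref{A1} the limit is not a Brownian motion when $|\omega|$ is large. If $|\kappa|$ is small enough, depending on $g$, it is not a Brownian motion for any $\omega$.
\end{corollary}

Both statements are proved in Section \ref{sec:proof}.

\begin{remark}\label{rem:meaning}
Suppose $\Re\sigma\ne0$. Take a centered Lorentzian $g$ with $g(0)=\rho$, and let $\kappa=1/\Re\sigma$, so that $\sigma(0)=\sigma$. Replace the Poisson process in \eqref{eq:infinite} by a finite one of intensity $g(y_N+x/N)$, where $y_N\to0$ is a small random shift. The proof shows that the solutions converge to $X^\sigma$ on an interval $[0,\tau_0]$, at a polynomial rate. Later times are reached by composition. This is the sense in which $X^\sigma$ solves \eqref{eq:infinite}. Other cutoffs can shift $\Re\sigma$ by the Hilbert transform of the cutoff profile, and they have no further effect.
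\end{remark}

\subsection{Example: Lorentzian frequencies}
For $g(\omega)=1/(\pi(1+\omega^2))$ we have $m(z)=1/(2(z-i))$. The effective coupling in \eqref{eq:infinite} and the short-time variance are
\[
\frac1{\Re\sigma(\omega)}=\frac{2\kappa(1+\omega^2)}{2(1+\omega^2)-\kappa\omega},\qquad
\frac{\pi g(\omega)}{|\sigma(\omega)|^2}=\frac{\kappa^2}{1+(\omega-\kappa/2)^2}.
\]
For $|\kappa|>4$, the distant oscillators reverse the sign of the coupling on an interval of frequencies. At the endpoints the effective coupling is infinite, and Theorem \ref{thm:main} still applies. By varying $\omega$ and the width of the Lorentzian, one obtains every $\sigma$ in the lower half-plane.

\section{Stability Estimates for Oscillators in a Rough Field}\label{sec:stability}

This section is deterministic. Fix a base time $t$. The solutions of \eqref{eq:driven} with frequency $\xi$ are $u(r)=e^{i\xi(r-t)}\,G(r)\cdot u(t)$. Here $G(r)=G(r;\xi)\in SU(1,1)$ acts by M\"obius transformations and solves
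\[
\dot G=\frac i2\begin{pmatrix}0&Ue^{-i\xi(r-t)}\\-\overline Ue^{i\xi(r-t)}&0\end{pmatrix}G,\qquad G(t)=\mathrm{Id}.
\]
If $U$ is $\lambda$-good on $J=[s,r]$ and $\lambda|J|\le1$, then Lyons' estimate (Appendix \ref{app}) gives
\begin{equation}\label{eq:expansion}
G(r)G(s)^{-1}=\begin{pmatrix}1+\frac14A_J&\frac i2e^{i\xi t}W_J\\[2pt]-\frac i2e^{-i\xi t}\overline{W_J}&1+\frac14\overline{A_J}\end{pmatrix}+O\big((\lambda|J|)^{6/5}\big).
\end{equation}
In particular, these matrices stay in a fixed compact set. Also $\Re A_J=\frac12|W_J|^2$, while $\Im A_J$ contributes a rotation by the angle $\frac12\Im A_J$.

The following large sieve inequality loses no logarithm, which is essential for what follows.

\begin{lemma}\label{lem:sieve}
Let $t$ be an endpoint of $J$, let $\lambda|J|\le1$, and let $U,\tilde U$ be $\lambda$-good on $J$. Put $Y_j(r)=(G(r;\xi_j),\tilde G(r;\xi_j))$. Let $F_j$ be complex functions of a pair of matrices with $\|F_j\|_{C^2}\le1$. Then, for either sign and all $c\in\mathbb C^n$,
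\begin{align}
\Big\|\sum_jc_je^{\pm i\xi_j(r-t)}\Big\|_J&\le C|c|,\label{eq:sieve0}\\
\Big\|\sum_jc_je^{\pm i\xi_j(r-t)}\big[F_j(Y_j(r))-F_j(Y_j(t))\big]\Big\|_J&\le C(\lambda|J|)^{2/5}|c|.\label{eq:sieve}
\end{align}
\end{lemma}

\begin{proof}
After conjugation, translation and time reversal, we may take the plus sign and assume that $t=0$ is the left endpoint.

Let $\varphi\ge\1_{[-1,1]}$ be a Schwartz function. Every interval of length $\log N$ contains at most $C\log N$ frequencies. So $f(r)=\sum_jc_je^{i\xi_jr}$ satisfies, by Schur's test,
\[
\int\varphi((r-r_0)\log N)|f(r)|^2dr\le\frac1{\log N}\sum_{j,k}|c_j||c_k|\Big|\hat\varphi\Big(\frac{\xi_j-\xi_k}{\log N}\Big)\Big|\le C|c|^2 .
\]
This proves \eqref{eq:sieve0} on every interval of length at most $2/\log N$.

Next let $J'\subset J$ have left endpoint $a$. We claim that
\begin{equation}\label{eq:first}
\Big\|\sum_jc_je^{i\xi_jr}W_{[a,r]}(\xi_j)\Big\|_{J'}+\Big\|\sum_jc_je^{i\xi_jr}\overline{W_{[a,r]}(\xi_j)}\Big\|_{J'}\le C(\lambda|J'|)^{1/2}|c| .
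\end{equation}
On $J'$ the first sum is the convolution of $U\1_{J'}$ with $f\1_{[0,|J'|]}$, so Plancherel's theorem bounds it. The second sum is $\int_a^r\overline{U(s)}f(r+s)ds$. Split $\{s<r\}$ into the squares $K^-\times K^+$, with $K$ dyadic in $J'$. By Plancherel's theorem, one square contributes at most $(\lambda|K|)^{1/2}\|f\|_{K+K}$ in $L^2(K^+)$. Within one generation the sets $K^+$ are disjoint, and so are the sets $K+K$. Generation $k$ therefore contributes at most $C(2^{-k}\lambda|J'|)^{1/2}|c|$. Summing proves \eqref{eq:first}.

Let $\mathbf W_j(s,r)$ be the vector formed by $W_{[s,r]}[U](\xi_j)$, $W_{[s,r]}[\tilde U](\xi_j)$ and their conjugates. By \eqref{eq:expansion} and Taylor's formula,
\[
F_j(Y_j(r))-F_j(Y_j(s))=y_j(s)\cdot\mathbf W_j(s,r)+R_j(s,r),
\]
where
\[
|y_j|\le C,\qquad |y_j(r)-y_j(s)|\le C(\lambda|r-s|)^{2/5},\qquad |R_j(s,r)|\le C(\lambda|r-s|)^{4/5}.
\]
Take $s=0$. The first term is handled by \eqref{eq:first}. For the second, let $r_k$ be the left endpoint of the dyadic interval of generation $k$ that contains $r$. Telescoping gives
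\[
R_j(0,r)=\sum_{k\ge0}\Big[R_j(r_k,r_{k+1})+\big(y_j(r_{k+1})-y_j(r_k)\big)\cdot\mathbf W_j(r_{k+1},r)\Big].
\]
On an interval of generation $k+1$, both $r_k$ and $r_{k+1}$ are constant. By \eqref{eq:sieve0} and \eqref{eq:first}, the $k$-th term contributes at most $C(2^{-k}\lambda|J|)^{4/5}|c|$ in $L^2$ of that interval. Its contribution in $L^2(J)$ is at most $2^{(k+1)/2}$ times this. Since $4/5>1/2$, the series converges.
\end{proof}

\begin{proposition}\label{prop:kernel}
Let $I$ have left endpoint $t$, with $\lambda|I|\le1$. Let $u,\tilde u$ be driven by fields $U,\tilde U$ that are $\lambda$-good on $I$, and suppose that $\tilde u$ is generic throughout $I$. Put $D=U-\tilde U$ and $\delta=u(t)-\tilde u(t)$. Then
\begin{align}
\Big\|\sum_j(u_j-\tilde u_j)-\Psi_t[\delta]-L_tD\Big\|_I&\le C(\lambda|I|)^{2/5}\big(|\delta|+\|D\|_I\big),\label{eq:kernel}\\
\sup_I|u-\tilde u|&\le C\big(|\delta|+\|D\|_I\big).\label{eq:state}
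\end{align}
\end{proposition}

\begin{proof}
Let $\Phi^j_{s,\tau}$ be the M\"obius map that solves \eqref{eq:driven} with field $U$ from time $s$ to time $\tau$. Differentiating $\Phi^j_{s,\tau}(\tilde u_j(s))$ in $s$ gives
\begin{equation}\label{eq:duhamel}
\begin{split}
u_j(\tau)-\tilde u_j(\tau)={}&\Phi^j_{t,\tau}(u_j(t))-\Phi^j_{t,\tau}(\tilde u_j(t))\\
&+\frac i2\int_t^\tau\partial\Phi^j_{s,\tau}(\tilde u_j(s))\big[D(s)+\overline{D(s)}\tilde u_j(s)^2\big]ds .
\end{split}
\end{equation}
The first line equals $\delta_je^{i\xi_j(\tau-t)}F_j(G(\tau))$, where the $F_j$ are uniformly smooth and $F_j(\mathrm{Id})=1$. By Lemma \ref{lem:sieve}, its sum over $j$ is $\Psi_t[\delta]$ up to the error allowed in \eqref{eq:kernel}.

For the integral term, split $\{s<\tau\}$ into the squares $K^-\times K^+$, with $K$ dyadic in $I$. On such a square, use the midpoint $t_K$ of $K$ as base time. Then
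\begin{align*}
\partial\Phi^j_{s,\tau}(\tilde u_j(s))&=e^{i\xi_j(\tau-s)}F^{(1)}\big(G(\tau),G(s),\tilde G(s),\tilde u_j(t_K)\big),\\
\partial\Phi^j_{s,\tau}(\tilde u_j(s))\,\tilde u_j(s)^2&=e^{i\xi_j(\tau+s-2t_K)}F^{(2)}\big(G(\tau),G(s),\tilde G(s),\tilde u_j(t_K)\big).
\end{align*}
Here $F^{(1)}$ and $F^{(2)}$ are fixed smooth functions. When the three matrices are the identity, they equal $1$ and $\tilde u_j(t_K)^2$ respectively.

The matrices range over a compact set. After a smooth extension and a Fourier expansion, each $F^{(l)}$ is a series of products
\[
\alpha(G(\tau))\,\beta(G(s),\tilde G(s),\tilde u_j(t_K))
\]
for which $\sum\|\alpha\|_{C^2}\|\beta\|_{C^2}\le C$. After summing over $j$, each product defines an operator $L^2(K^-)\to\mathbb C^n\to L^2(K^+)$. Lemma \ref{lem:sieve} bounds the second factor, and its dual bounds the first. Hence replacing the three matrices by the identity changes the operator by at most $C(\lambda|K|)^{2/5}$ in norm.

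After this replacement, and after subtracting the kernel of $L_t$, the remaining kernels are $\frac i2\hat\mu_1(\tau-s)$ and $\frac i2\hat\mu_2(\tau+s-2t_K)$, where
\[
\mu_1=\sum_j\delta_{\xi_j}-g(\xi/N)d\xi,\qquad\mu_2=\sum_j\tilde u_j(t_K)^2\delta_{\xi_j}.
\]
Their arguments lie in $[-|K|,|K|]$. We may therefore multiply them by $\chi(\cdot/|K|)$, where $\chi\in C_c^\infty$ equals $1$ on $[-1,1]$. By Plancherel's theorem, an integration by parts and Definition \ref{def:adm}, the operator norms are at most
\[
\sup_\nu|K|\Big|\int\hat\chi\big(|K|(\xi-\nu)\big)\mu_l(d\xi)\Big|\le C|K|\Big(\sqrt{\log N/|K|}+\log N\Big)\le C(\lambda|K|)^{1/2}.
\]
Squares of the same generation involve disjoint intervals. So generation $k$ contributes at most $C(2^{-k}\lambda|I|)^{2/5}\|D\|_I$. Summing over $k$ proves \eqref{eq:kernel}.

For \eqref{eq:state}, use $\tau$ as base time in \eqref{eq:duhamel} and apply the dual of Lemma \ref{lem:sieve} on $[t,\tau]$.
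\end{proof}

\begin{corollary}\label{cor:stab}
Let $I$ have left endpoint $t$. Let $u$ be a system that is generic throughout $I$ and whose field $V$ is $\lambda$-good on $I$. Let $v$ be driven by a $\lambda$-good field $U$, and put $\mathcal E=U-\kappa\sum_jv_j$. Then
\[
\sup_I|v-u|\le Ce^{C\lambda|I|}\big(|v(t)-u(t)|+\|\mathcal E\|_I\big).
\]
There is $c_0>0$ such that $\|\sum_j(v_j-u_j)\|_I\le C(|v(t)-u(t)|+\|\mathcal E\|_I)$ whenever $\lambda|I|\le c_0$.
\end{corollary}

\begin{proof}
Let $\Theta=\sum_j(v_j-u_j)$, so that $U-V=\mathcal E+\kappa\Theta$. If $\lambda|I|\le1$, then \eqref{eq:sieve0} and \eqref{eq:kernel} give
\[
\|(1-\kappa L_t)\Theta\|_I\le C\big(|v(t)-u(t)|+\|\mathcal E\|_I\big)+C(\lambda|I|)^{2/5}\|\Theta\|_I .
\]
Invert $1-\kappa L_t$ and absorb the last term. This proves the second claim. Now apply \eqref{eq:state} and iterate over intervals of length $c_0/\lambda$.
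\end{proof}

\section{On the Order Parameter in Equilibrium}\label{sec:equilibrium}

We first show that Lipschitz dependence on the phases implies goodness.

\begin{lemma}\label{lem:conc}
Let $u$ be uniform on the $n$-torus. Let $U[u]$ be a field on an interval $I$ with $|I|\le1$, such that $U[e^{i\alpha}u]=e^{i\alpha}U[u]$. Suppose that $u\mapsto U[u]\in L^2(I)$ is $\ell$-Lipschitz on a rotation-invariant set $\mathcal G$.
\begin{enumerate}[label=(\roman*)]
\item $\E\big[\1_{\mathcal G}|W_J[U](\xi)|^2\big]\le C\ell^2|J|$ for all $J\subset I$ and $\xi\in\R$.
\item Suppose also that $\Prob(\mathcal G)\ge0.99$ and $|U|+|\dot U|\le N^{10}$. There is $C(\ell)$ such that $U$ is $C(\ell)\log N$-good on $I$, for all $u\in\mathcal G$ outside a set of probability $N^{-100}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $U|_{\mathcal G}$ to an $\ell$-Lipschitz map on the torus by Kirszbraun's theorem. Then replace the extension by the average of $e^{-i\alpha}U[e^{i\alpha}u]$ over $\alpha$. The result is still an $\ell$-Lipschitz extension, and it has mean zero. For this extension, $W_J(\xi)$ is centered and $\ell|J|^{1/2}$-Lipschitz. Concentration of measure gives (i). It also gives $|W_J(\xi)|\le C(\ell)(|J|\log N)^{1/2}$, outside a set whose probability is any prescribed negative power of $N$.

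The bounds required for goodness are trivial when $|J|\le N^{-30}$. Otherwise, for $|\xi|\geq N^{60}$, they follow from an integration by parts. The remaining pairs $(J,\xi)$ are covered, to any polynomial precision, by a net of polynomial size. Thus the bound on $W_J(\xi)$ holds for all $J$ and $\xi$ on a set $\mathcal G'\subset\mathcal G$ with $\Prob(\mathcal G\setminus\mathcal G')\le N^{-101}$.

For $J=[a,a']$ and any two fields, Fubini's theorem gives
\[
|A_J[U]-A_J[\tilde U]|\le\Big(\sup_{r\in J}|W_{[a,r]}[U]|+\sup_{s\in J}|W_{[s,a']}[\tilde U]|\Big)|J|^{1/2}\|U-\tilde U\|_J .
\]
So $A_J(\xi)$ is $C(\ell)|J|\sqrt{\log N}$-Lipschitz on $\mathcal G'$. Next iterate \eqref{eq:chen} down to intervals of length at most $N^{-30}$. By (i), each of the $O(\log N)$ generations contributes at most $C\ell^2|J|$ in mean. Hence $\E[\1_{\mathcal G}|A_J(\xi)|]\le C(\ell)|J|\log N$.

Extend the real and imaginary parts of $A_J(\xi)$ from $\mathcal G'$ to Lipschitz functions on the torus. By Markov's inequality, their medians are at most $C(\ell)|J|\log N$ in absolute value. Concentration about the median and the same net give $|A_J(\xi)|\le C(\ell)|J|\log N$ for all $J$ and $\xi$, with the required probability.
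\end{proof}

For the rest of the paper we fix
\[
\eps=\tfrac1{100},\qquad R=N^{1-\eps},\qquad M=N^{1-4\eps}.
\]
Let $\psi$ be a smooth probability density supported in $[-\frac12,\frac12]$, and let $\psi_M=M^{-1}\psi(\cdot/M)$. Put
\[
\pin=\psi_M*\1_{\{|\nu|\le R-3M/2\}},\qquad\pout=\psi_M*\1_{\{|\nu|\ge R+3M/2\}}.
\]
A \emph{filter} is one of the symbols $\pin$, $\pout$, $1\pm\pin$, $1\pm\pout$. The corresponding capital letter denotes the multiplier $e^{i\nu\tau}\mapsto p(\nu)e^{i\nu\tau}$. It is convolution with a measure of total variation $O(\log N)$. This measure has \emph{negligible tails}, meaning that its variation outside $[-N^{-1/2},N^{-1/2}]$ is smaller than any power of $N$.

\begin{proposition}\label{prop:good}
There is a constant $C_1$ such that the following holds with $\lambda=C_1\log N$. For a system in equilibrium, with probability $1-O(N^{-50})$, on the interval $[-1,2]$:
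\begin{enumerate}[label=(\roman*)]
\item $u$ is generic and $|V|\le N^{1/2+\eps}$;
\item $Z$, $V$ and $PV$, for every filter $p$, are $\lambda$-good.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) is Lemma \ref{lem:typical}. For (ii), let $\lambda_0$ be a large multiple of $\log N$, chosen below. Let $q_k$ be the probability that $Z$ is not $\lambda_0$-good on $I_k=[0,2^kN^{-3}]$. Since $|Z|\le CN$, we have $q_0=0$.

Let $\mathcal G$ be the set of initial states for which $Z$ is $\lambda_0$-good on both halves of $I_{k+1}$ and $u$ is generic throughout $I_{k+1}$. This set is rotation invariant. By stationarity, $\Prob(\mathcal G^c)\le2q_k+N^{-100}$.

On $\mathcal G$ the field $V$ is $C\lambda_0$-good on $I_{k+1}$. Suppose $C\lambda_0|I_{k+1}|\le c_0$. Then Corollary \ref{cor:stab}, with $\mathcal E=0$, shows that $u(0)\mapsto Z\in L^2(I_{k+1})$ is $\ell$-Lipschitz on $\mathcal G$. The constant $\ell$ \emph{does not depend on $\lambda_0$}. We may therefore choose $\lambda_0=C(\ell)\log N$ as in Lemma \ref{lem:conc}, and we obtain
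\[
q_{k+1}\le2q_k+2N^{-100}.
\]
The induction continues up to an interval $I$ of length at least $c/\log N$, on which the failure probability is at most $N^{-96}$.

On the last set $\mathcal G$, the field $P(\1_IV)$ is also a Lipschitz function of $u(0)$, with constant $C$. On the middle third of $I$ it differs from $PV$, in $C^1$, by less than any power of $N$. Lemma \ref{lem:conc} therefore applies to it there. To finish, cover $[-1,2]$ by $O(\log N)$ translates of that middle third and use stationarity.
\end{proof}

From now on $\lambda$ is a fixed large multiple of $\log N$. The exceptional events of Proposition \ref{prop:good} contribute negligibly to all expectations below, and we do not mention them again.

For a state $w$, define the dressed free field
\[
V^t[w](\tau)=\sum_j\frac{w_j}{\sigma(\xi_j/N)}e^{i\xi_j(\tau-t)} .
\]
By \eqref{eq:sigma}, for $\tau\ge t$,
\[
(1-\kappa L_t)V^t[w](\tau)-\kappa\Psi_t[w](\tau)=\frac{i\kappa}2\int_{-\infty}^tN\hat g(N(\tau-s))V^t[w](s)ds .
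\]
Suppose that $w$ is the union of at most two subfamilies, each uniform on its torus. Then $\E|V^t[w](s)|^2\le CN$, and hence
\begin{equation}\label{eq:transient}
\E\big|(1-\kappa L_t)V^t[w](\tau)-\kappa\Psi_t[w](\tau)\big|^2\le CN\big(1+N(\tau-t)\big)^{-2}.
\end{equation}

\begin{lemma}\label{lem:linear}
Consider a system in equilibrium. Let $J\subset[0,1]$ have left endpoint $t$ and satisfy $\frac12N^{-1/4}\le|J|\le N^{-\eps}$. Let $\mathcal K$ be convolution with a finite measure that has negligible tails and whose symbol is bounded by $C$. Then
\[
\E\big\|\mathcal K\big(V-V^t[u(t)]\big)\big\|_J^2\lesssim N|J|^{9/5}.
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:kernel} with $\tilde U=0$ and $\tilde u(t)=u(t)$. The free motion $\tilde u$ is generic by Lemma \ref{lem:typical}. We get
\[
\|(1-\kappa L_t)V-\kappa\Psi_t[u(t)]\|_J\lesssim|J|^{2/5}\|V\|_J .
\]
Since $\E|V(\tau)|^2\le CN$, this and \eqref{eq:transient} prove the claim when $\mathcal K$ is the identity.

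For general $\mathcal K$, consider first the points of $J$ at distance at least $N^{-1/2}$ from its endpoints. There we may multiply $V-V^t[u(t)]$ by $\1_J$ with negligible error, and then use Plancherel's theorem. Both $V$ and $V^t[u(t)]$ are stationary processes, so their images under $\mathcal K$ have second moments at most $CN$. The two end strips therefore contribute at most $CN^{1/2}\le CN|J|^{9/5}$.
\end{proof}

The next lemma computes the effect of nonresonant frequencies.

\begin{lemma}\label{lem:area}
Let $V,V'$ be the fields of two systems in equilibrium, with any joint law. Let $p,q$ be filters, and let $\xi$ be at distance at least $M$ from $\operatorname{supp}p$. Let $J\subset[0,1]$ with $\lambda|J|\le1$.
\begin{enumerate}[label=(\roman*)]
\item On the events of Proposition \ref{prop:good}, $|W_J[PV](\xi)|\le N^{-2/5}$. If the supports of $p$ and $q$ are at distance at least $M$, then also
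\[
|A_J[PV,QV'](\xi)|+|A_J[QV',PV](\xi)|\le N^{-2/5}.
\]
\item If $\frac12N^{-1/4}\le|J|\le N^{-1/4}$, then
\[
\E\Big|A_J[PV,QV](\xi)-i|J|\int\frac{p(\nu)q(\nu)S(\nu/N)}{\nu-\xi}d\nu\Big|\lesssim|J|N^{-5\eps}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k$ be the kernel with symbol $(1-\chi(\nu/M))/(i\nu)$, where $\chi\in C_c^\infty(-1,1)$ equals $1$ near $0$. Then $\|k\|_{L^1}\le C/M$, and $k$ has negligible tails. If a field has no spectrum in $(-M,M)$, its convolution with $k$ is a primitive of it.

The corrector $H=k*(e^{-i\xi\cdot}PV)$ is therefore a primitive of $e^{-i\xi\cdot}PV$. It satisfies $|H|\lesssim N^{1/2+\eps}/M=N^{-0.45}$ near $[0,1]$. This bounds $W_J[PV]$. If $t$ is the left endpoint of $J$, then
\begin{equation}\label{eq:corrector}
A_J[PV,QV'](\xi)=\int_J\overline{H(r)}e^{-i\xi r}QV'(r)dr-\overline{H(t)}\,W_J[QV'](\xi).
\end{equation}
The last term is $\lesssim N^{-0.45}$. If the supports are $M$ apart, the integrand has no spectrum in $(-M,M)$. Using $k$ once more, the integral is $\lesssim M^{-1}N^{-0.45}N^{1/2+\eps}$. Together with \eqref{eq:swap}, this proves (i).

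For (ii), take $V'=V$ in \eqref{eq:corrector}. The field $e^{i\xi\cdot}H$ is obtained from $V$ by the multiplier $p(\nu)/(i(\nu-\xi))$, which is bounded by $C/M$. By Lemma \ref{lem:linear} and the Cauchy--Schwarz inequality, we may replace $V$ by $V^t[u(t)]$ in the integral. The mean error is $\lesssim M^{-1}N|J|^{7/5}\le|J|N^{-6\eps}$.

The integral is now a linear combination of the products $\overline{u_j(t)}u_l(t)$. Those with $j\ne l$ are orthonormal. Their contribution has second moment at most
\[
CM^{-2}\sum_{j,l}\min\big(|J|,|\xi_j-\xi_l|^{-1}\big)^2\le CM^{-2}N|J|,
\]
which is less than $(|J|N^{-5\eps})^2$. The diagonal terms sum to $i|J|\sum_jf(\xi_j)$, where
\[
f(\nu)=\frac{p(\nu)q(\nu)}{|\sigma(\nu/N)|^2(\nu-\xi)} .
\]
Since $\partial_\omega m\in L^2$, the total variation of $f$ is at most $C/M$. By admissibility, $\sum_jf(\xi_j)$ differs from $\int f(\nu)g(\nu/N)d\nu$ by $\lesssim N^{1/2}/M$.
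\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $\Lambda=Ce^{C\lambda\tau_0}$ be the constant of Corollary \ref{cor:stab} on an interval $[0,\tau_0]$. After enlarging $C$, it also bounds the Lipschitz constant of the flow of \eqref{eq:driven} over any subinterval, for a $\lambda$-good field; this follows from \eqref{eq:expansion}. Since $\lambda\le C\log N$, we can fix $\tau_0\in(0,1)$, independent of $N$, such that
\[
\Lambda\le N^{\eps/100}.
\]

\subsection{Comparison of two systems}
The central step shows that the oscillators in a frequency window feel the others only through $\sigma$.

\begin{proposition}\label{prop:compare}
Let $u,u'$ be systems in equilibrium for pairs $(g,\kappa)$ and $(g',\kappa')$. Assume that $g=g'$ on $[-N^{-\eps},N^{-\eps}]$ and that $1/\sigma(0)-1/\sigma'(0)=O(N^{-\eps})$. Put $\Omega=\kappa-\kappa'$. Assume that the oscillators with $|\xi_j|\le R$ and those with $|\xi'_j-\Omega|\le R$ carry the same labels, with $\xi_j'=\xi_j+\Omega$ and $u_j'(0)=u_j(0)$. Then
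\[
\sup_{\tau\le\tau_0}\E\sum_{|\xi_j|\le R}|u_j(\tau)-u'_j(\tau)|^2\le RN^{-\eps/4}.
\]
\end{proposition}

\begin{proof}
Define the spliced field and the spliced state by
\[
U=\Pin V'+\Pout V,\qquad w_j=\begin{cases}u_j'&\text{if }|\xi_j|\le R,\\u_j&\text{if }|\xi_j|>R.\end{cases}
\]
Let $v$ be driven by $U$, with frequencies $\xi_j$ and $v(0)=u(0)=w(0)$. We show that $v$ is close to $w$ and that it almost solves the first system.

\emph{Step 1: $U$ is good.} Both summands of $U$ are good by Proposition \ref{prop:good}, so only the two mixed terms of $A_J[U]$ need a bound. Every $\xi$ is at distance at least $M$ from the support of $\pin$ or from that of $\pout$. By Lemma \ref{lem:area}(i), the mixed terms are at most $N^{-2/5}$. Iterating \eqref{eq:chen} shows that they are also at most $C\lambda|J|\log N$. The smaller of these two bounds is at most $(\lambda|J|)^{4/5}$. Hence $U$ is $C\lambda$-good on $[0,\tau_0]$. We assume that $\lambda$ was chosen large enough to absorb this constant.

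\emph{Step 2: $v$ is close to $w$.} Let $d(\xi)=\big||\xi|-R\big|$. Fix $\xi$ with $d(\xi)\ge3M$, and an interval $J$ as in Lemma \ref{lem:area}(ii). In this step, $\approx$ denotes equality up to an error whose absolute value has mean $\lesssim|J|N^{-5\eps}$. Note that $N^{-2/5}\approx0$ and $(\lambda|J|)^{6/5}\approx0$. We abbreviate $S(\nu/N)$ and $S'(\nu/N)$ to $S$ and $S'$. For $|\nu|\le R$ we have $S-S'=O(N^{-\eps})$.

Suppose first that $|\xi|>R$. Lemma \ref{lem:area}(i) gives $W_J[U]\approx W_J[V]$. By \eqref{eq:swap} and Lemma \ref{lem:area},
\begin{align*}
\Im A_J[V]-\Im A_J[\Pout V]&\approx\Im A_J[(1-\Pout)V,(1+\Pout)V]\approx|J|\int\frac{(1-\pout^2)S}{\nu-\xi}d\nu,\\
\Im A_J[U]-\Im A_J[\Pout V]&\approx\Im A_J[\Pin V']\approx|J|\int\frac{\pin^2S'}{\nu-\xi}d\nu .
\end{align*}
The two numerators differ by $O(N^{-\eps})$ on $|\nu|\le R-2M$, and they vanish for $|\nu|\ge R+2M$. Thus $\Im A_J[U]-\Im A_J[V]\approx O(|J|a(\xi))$, where
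\[
a(\xi)=N^{-\eps}\log\big(1+2R/d(\xi)\big)+M/d(\xi).
\]

Suppose next that $|\xi|<R$. In the same way, $W_J[U]\approx W_J[V']$ and
\[
\Im A_J[U]-\Im A_J[V']\approx|J|\int\frac{\pout^2S-(1-\pin^2)S'}{\nu-\xi}d\nu .
\]
Up to $O(M/d(\xi))$, the integral equals $\int_{|\nu|>R}(S-S')(\nu-\xi)^{-1}d\nu$. As a function of $\nu$, the difference $S-S'$ is $C/N$-Lipschitz. So its principal value integral over $[-R,R]$ is $O(N^{-\eps}\log N)$. By \eqref{eq:KK}, its principal value integral over $\R$ is
\[
2\Omega-2\Re\Big(\frac1{\sigma(\xi/N)}-\frac1{\sigma'(\xi/N)}\Big)=2\Omega+O(N^{-\eps}).
\]
Thus $\Im A_J[U]-\Im A_J[V']\approx2\Omega|J|+O(|J|a(\xi))$, where now
\[
a(\xi)=N^{-\eps}\log N+M/d(\xi).
\]
By \eqref{eq:expansion}, the term $2\Omega|J|$ produces a rotation by $\Omega|J|$. Raising the frequency from $\xi$ to $\xi+\Omega$ produces the same rotation, up to $O(|J|(\lambda|J|)^{2/5})$. This follows from variation of constants, because the derivative of the phase flow over subintervals of $J$ is $1+O((\lambda|J|)^{2/5})$.

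Consequently, let $d(\xi_j)\geq 3M$, and compare the flow maps over $J$ of the equations solved by $v_j$ and by $w_j$. By \eqref{eq:expansion}, they differ uniformly on the circle by at most $C|J|a(\xi_j)$ plus a term $\approx0$. Divide $[0,\tau_0]$ into such intervals $J$ and telescope, using the Lipschitz bound $\Lambda$. Between grid points, the increments of $e^{-i\xi_j\tau}v_j$ and $e^{-i\xi_j\tau}w_j$ are $\lesssim N^{-1/8}$. We obtain
\[
\sup_{[0,\tau_0]}|v_j-w_j|\le C\Lambda\big(a(\xi_j)+e_j\big),\qquad\E e_j\lesssim N^{-5\eps}.
\]
Admissibility gives $\sum_ja(\xi_j)^2\lesssim RN^{-2\eps}+M$, and at most $CM$ indices have $d(\xi_j)<3M$. Since $|v_j-w_j|\le2$, it follows that
\begin{equation}\label{eq:vw}
\sup_{\tau\le\tau_0}\E|v(\tau)-w(\tau)|^2\lesssim\Lambda^2N^{1-3\eps}.
\end{equation}

\emph{Step 3: the residual is small.} Divide $[0,\tau_0]$ into intervals $J$ of length comparable to $N^{-5\eps/3}$, and let $t$ be the left endpoint of one of them. The state $w(t)$ is the union of two uniform subfamilies, so its free motion is generic by Lemma \ref{lem:typical}. Apply Proposition \ref{prop:kernel} to $v$ and this free motion. For $\mathcal E=U-\kappa\sum_jv_j$, it gives
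\begin{equation}\label{eq:res}
\|\mathcal E\|_J\lesssim\big\|(1-\kappa L_t)U-\kappa\Psi_t[w(t)]\big\|_J+|J|^{2/5}\|U\|_J+|v(t)-w(t)| .
\end{equation}
By Lemma \ref{lem:linear}, applied to each system, $U$ agrees on $J$ with
\[
\sum_j\frac{\pin(\xi_j')u'_j(t)}{\sigma'(\xi_j'/N)}e^{i\xi_j'(\tau-t)}+\sum_j\frac{\pout(\xi_j)u_j(t)}{\sigma(\xi_j/N)}e^{i\xi_j(\tau-t)},
\]
up to an error whose squared $L^2(J)$ norm has mean $\lesssim N|J|^{9/5}$. Compare this expression with $V^t[w(t)]$ term by term, using orthogonality within each of the two sums. At each $\tau\in J$, the difference has second moment at most $C(M+RN^{-2\eps}+R|J|^2)$. Hence
\[
\E\|U-V^t[w(t)]\|_J^2\lesssim|J|N^{1-4\eps/3}.
\]
Insert this bound, \eqref{eq:transient}, \eqref{eq:vw} and $\E|U|^2\le CN$ into \eqref{eq:res}, and sum over $J$. The result is
\[
\E\|\mathcal E\|^2_{[0,\tau_0]}\lesssim N^{1-4\eps/3}+N^{5\eps/3}\Lambda^2N^{1-3\eps}\lesssim\Lambda^2N^{1-4\eps/3}.
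\]
Corollary \ref{cor:stab} now gives $\E|v(\tau)-u(\tau)|^2\lesssim\Lambda^4RN^{-\eps/3}$. Together with \eqref{eq:vw} and $\Lambda^4\le N^{\eps/25}$, this proves the proposition.
\end{proof}

\begin{lemma}\label{lem:few}
Let $u,u'$ be systems in equilibrium with the same $\kappa$. Suppose that, apart from $n_0\geq1$ oscillators, they have the same frequencies and initial phases. Then
\[
\sup_{\tau\le\tau_0}\E\sum_{j\text{ common}}|u_j(\tau)-u'_j(\tau)|^2\lesssim\Lambda^2n_0 .
\]
\end{lemma}

\begin{proof}
Let $v$ be driven by $V'$, with the frequencies and initial phases of $u$. Then $v_j=u_j'$ for the common oscillators. The residual $V'-\kappa\sum_jv_j$ is $\kappa$ times a signed sum of $n_0$ oscillators driven by $V'$. Apply Lemma \ref{lem:sieve} on intervals of length $1/\lambda$. It shows that the squared norm of the residual on $[0,\tau_0]$ is at most $C\lambda n_0$. Now use Corollary \ref{cor:stab}.
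\end{proof}

These two estimates also control the displacements uniformly in time. For paths on $[0,\tau_0]$, write $\operatorname{dist}(X,X')=1\wedge\sup|X-X'|$. By \eqref{eq:expansion}, the increments of a displacement over $J$ are $O((\lambda|J|)^{1/2})$ when $\lambda|J|\le1$. Consider the time interval just before $|X_j-X_j'|$ first reaches $\operatorname{dist}(X_j,X_j')$. It shows that, for matched oscillators,
\begin{equation}\label{eq:sup}
\operatorname{dist}(X_j,X_j')^4\le C\lambda\int_0^{\tau_0}|u_j-u_j'|^2d\tau .
\end{equation}

\subsection{Construction of the limit}
Let $\Pi$ be a Poisson process on $\R\times(0,\infty)\times\T$ with intensity $dx\,dh\,d\theta/2\pi$. Fix $(g,\kappa)$ satisfying \ref{A1}. For real $N$ and $\omega$, form a system from a tagged oscillator, of frequency $0$ and uniform phase, and from the points $(x,\theta)$ of $\Pi$ with $h\le g(\omega+x/N)$. We measure the phases in $\Pi$ relative to the tagged one. Let $Y_N(\omega)\in C([0,\tau_0])$ be the displacement of the tagged oscillator.

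\emph{Step 1: a Cauchy estimate.} Let $(g',\kappa')$ also satisfy \ref{A1}, and let $N\le N'\le2N$. Let $\omega_0,\omega_0'$ lie in a compact set and satisfy $\sigma(\omega_0)-\sigma'(\omega_0')=O(N^{-\eps})$. Let $\zeta,\zeta'$ be independent and uniform on $[-1,1]$, and independent of $\Pi$. We claim that, with $\gamma=\eps/20$,
\begin{equation}\label{eq:cauchy}
\E\operatorname{dist}\big(Y_N(\omega_0+N^{-\eps}\zeta),\,Y'_{N'}(\omega'_0+N'^{-\eps}\zeta')\big)\le CN^{-\gamma}.
\end{equation}
Here and below, $C$ may also depend on the bounds in \ref{A1}, on the compact set, and on the minima of $g$ and $g'$ near that set.

For $|y|\le2N^{-\eps}$, put
\[
g_1=g(\omega_0+\cdot),\qquad g_2=g'\big(\omega_0'+y+\tfrac N{N'}\,\cdot\big),\qquad g_3=g_2+\chi(N^\eps\cdot)(g_1-g_2),
\]
where $\chi\in C_c^\infty$ takes values in $[0,1]$ and equals $1$ on $[-1,1]$. Taking imaginary parts in the hypothesis gives $g_1(0)-g_2(0)=O(N^{-\eps})$. So $g_3-g_2=N^{-\eps}f_N(N^\eps\cdot)$, where $f_N$ is bounded in $C^4$ and has fixed compact support. It follows that
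\[
\int|\hat g_3-\hat g_2|dt=O(N^{-\eps}),\qquad \int|t||\hat g_3-\hat g_2|dt=O(1).
\]
Hence $(g_3,\kappa')$ is regular, uniformly in $N$, and its function $\sigma$ differs from that of $(g_2,\kappa')$ by $O(N^{-\eps})$.

Form three systems, without a tagged oscillator, from the points of $\Pi$ below $g_l(x/N)$ for $l=1,2,3$. Give them the couplings $\kappa$, $\kappa'$ and $\kappa'$. By Lemma \ref{lem:typical}, their frequencies are admissible with probability $1-O(N^{-2})$. Condition on these frequencies.

Proposition \ref{prop:compare} applies to systems $1$ and $3$, after all frequencies of system $3$ are shifted by $\kappa-\kappa'$. Lemma \ref{lem:few} applies to systems $2$ and $3$, with $\E n_0\le CRN^{-\eps}$. By \eqref{eq:sup} and H\"older's inequality,
\[
\E\sum_j\operatorname{dist}(X^{(1)}_j,X^{(2)}_j)\le CRN^{-\gamma},
\]
where the sum runs over the oscillators with $|\xi_j|\le R$ that belong to both systems $1$ and $2$. These form a Poisson process whose intensity is bounded below on $[-R,R]$. The Mecke formula and the translation invariance of $\Pi$ give
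\[
\frac1R\int_{-R}^R\E\operatorname{dist}\big(Y_N(\omega_0+x/N),\,Y'_{N'}(\omega_0'+y+x/N')\big)dx\le CN^{-\gamma}.
\]
Averaging over $y$ proves \eqref{eq:cauchy}.

\emph{Step 2: the limit on $[0,\tau_0]$.} Take independent copies $\zeta_k$ of $\zeta$. By \eqref{eq:cauchy}, the paths $Y_{2^k}(\omega_0+2^{-k\eps}\zeta_k)$ converge almost surely to a limit $Y_\infty(\omega_0)$.

Let $\eta$ consist of the points $(x,\theta)$ of $\Pi$ with $h\le g(\omega_0)$. It has law $\mathbf P_{g(\omega_0)}$. Keep $\eta$ fixed and resample the rest of $\Pi$, heights included, in a bounded range of $x$. Resample also finitely many $\zeta_k$. Almost surely, the finite systems are unchanged for all large $k$. By Kolmogorov's zero--one law, applied conditionally on $\eta$, the limit is a function of $\eta$ alone.

By \eqref{eq:cauchy}, this function depends on $(g,\kappa,\omega_0)$ only through $\sigma=\sigma(\omega_0)$. When two pairs are compared, this holds on the shorter of their two intervals $[0,\tau_0]$. We call the function $X^\sigma$. Then
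\begin{equation}\label{eq:rate}
\E\operatorname{dist}\big(Y_N(\omega_0+N^{-\eps}\zeta),\,X^{\sigma(\omega_0)}(\eta)\big)\le CN^{-\gamma}.
\end{equation}
Estimate \eqref{eq:cauchy} also shows that $Y_\infty(\omega_0)$ is continuous in probability in $\omega_0$. In particular it has a jointly measurable version. Integrating \eqref{eq:rate} over $\omega_0$ and using this continuity, we obtain
\begin{equation}\label{eq:averaged}
\int g(\omega)\,\E\operatorname{dist}\big(Y_N(\omega),Y_\infty(\omega)\big)d\omega\longrightarrow0 .
\end{equation}

\emph{Step 3: exactly $N$ oscillators.} Let $n$ be an independent Poisson variable of mean $N$. Compare the systems formed by the first $N$ and by the first $n$ terms of an infinite sequence as in \ref{A2}. By Lemma \ref{lem:few} and \eqref{eq:sup}, the displacements of all but $o(N)$ oscillators agree up to $o(1)$, in probability. Their configurations in any bounded window also agree, apart from $o(N)$ exceptions.

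For the Poisson system, the Mecke formula identifies the law of the displacement of a typical oscillator with that of $Y_N(\omega)$, where $\omega$ has density $g$. By exchangeability and \eqref{eq:averaged},
\begin{equation}\label{eq:short}
\big(\omega_1,\eta^N(0),X_1^N|_{[0,\tau_0]}\big)\Longrightarrow\big(\omega,\eta,X^{\sigma(\omega)}(\eta)\big).
\end{equation}

\emph{Step 4: all times.} Given $\delta>0$, choose a continuous map $f:\R\times\mathcal N\to C([0,\tau_0])$ such that
\[
\E\operatorname{dist}\big(f(\omega,\eta),X^{\sigma(\omega)}(\eta)\big)<\delta .
\]
Let $e_k$ be the distance between $X_k^N$ and the value of $f$ at $\omega_k$ and the initial configuration seen from oscillator $k$. By \eqref{eq:short}, $\limsup_N\E e_1<\delta$. For each $r>0$, exchangeability and the Cauchy--Schwarz inequality give
\[
\E\sum_{k:\,N|\omega_k-\omega_1|\le r}e_k=\E\big[e_1\,\#\{k:N|\omega_k-\omega_1|\le r\}\big]\le C(r)(\E e_1)^{1/2}.
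\]
The same bound holds in the limit, by the Mecke formula. So the displacements of all neighbors of oscillator $1$ are approximated simultaneously by continuous functions of $(\omega_1,\eta^N(0))$. Letting $\delta\to0$ shows that, for each $\tau\le\tau_0$, \eqref{eq:short} holds jointly with $\eta^N(\tau)\Rightarrow T_\tau^{\sigma(\omega)}\eta$.

Now take any grid $0=t_0<t_1<\dots<t_l$ with steps at most $\tau_0$. By stationarity, the preceding statement applies to each step. Hence the family consisting of $\omega_1$, the configurations $\eta^N(t_i)$ and the increments of $X_1^N$ on the steps is tight. In every limit point,
\[
\eta_{i+1}=T^{\sigma(\omega)}_{t_{i+1}-t_i}\eta_i,
\]
and the increment on the $i$-th step is $X^{\sigma(\omega)}(\eta_i)$. These relations determine the limit point. They define $X^\sigma$ on $[0,\infty)$ and prove (ii). Since the steps may be arbitrarily short, the extension depends only on $\sigma$.

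Each $\eta_i$ has law $\mathbf P_{g(\omega)}$, and different grids give the same limit. This proves (i) for almost every $\omega$. For a prescribed $\sigma=\sigma(\omega_0)$, run the same argument with the systems defining $Y_N(\omega_0+N^{-\eps}\zeta)$, using \eqref{eq:rate} in place of \eqref{eq:short}. The Mecke formula again transfers the approximation to the neighbors. Indeed, moving the tagged point by $x$ shifts $\zeta$ by only $x/R$. \qed

\subsection{Proof of Corollary \ref{cor:main}}
In both parts we work with the system defining $Y_N(\omega_0+N^{-\eps}\zeta)$. We give the tagged oscillator the index $0$ and rotate all phases so that $u_0(0)=1$.

(i) Take $N=\tau^{-2/\gamma}$, so that $\lambda\le C\log(1/\tau)$. By \eqref{eq:rate}, it suffices to treat $Y_N$. With $J=[0,\tau]$, expansion \eqref{eq:expansion} gives
\[
Y_N(\tau)=\Re W_J[V](0)+O\big((\lambda\tau)^{4/5}\big).
\]
Let $V^{\rm lin}=\kappa(1-\kappa L_0)^{-1}\Psi_0[u(0)]$. By \eqref{eq:kernel} and Corollary \ref{cor:stab}, the map $u(0)\mapsto V-V^{\rm lin}\in L^2(J)$ is $C(\lambda\tau)^{2/5}$-Lipschitz on the event of Proposition \ref{prop:good}. Lemma \ref{lem:conc}(i) then gives $W_J[V-V^{\rm lin}](0)=o(\tau^{1/2})$ in probability.

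The operator $(1-\kappa L_0)^{-1}$ is also bounded on $L^1$. So \eqref{eq:transient} gives $\E\|V^{\rm lin}-V^0[u(0)]\|_{L^1(J)}\lesssim N^{-1/2}$.

It remains to consider $\Re W_J[V^0[u(0)]](0)$. Apart from the tagged term, which is $O(\tau)$, this is a centered Poisson sum. Its terms are $O(\tau)$, and its variance is
\[
\frac12\int S\big(\omega_0+N^{-\eps}\zeta+x/N\big)\frac{|e^{ix\tau}-1|^2}{x^2}dx=\pi S(\omega_0)\tau\,(1+o(1)).
\]
The central limit theorem for Poisson sums proves (i).

(ii) Rescaling time in \eqref{eq:model} shows that $X^{a\sigma}(\tau)$ has the law of $X^\sigma(\tau/a)$ for $a>0$. It therefore suffices to treat the standard Lorentzian with $\omega_0=0$ and $\kappa\to0$, for which $\sigma=1/\kappa-i/2$. These pairs are uniformly regular. Hence $\tau_0$ and the constant in \eqref{eq:rate} do not depend on $\kappa$. Take $N=|\kappa|^{-2/\gamma}$. Then $Y_N-X^\sigma=o(|\kappa|)$ in probability, and $\lambda\le C\log(1/|\kappa|)$.

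Suppose that $|f|\le1$ and $|f(r)-f(s)|\le(\lambda|r-s|)^{1/2}$. Approximate $f$ by step functions on successive dyadic partitions, down to length $N^{-10}$. Since $Z$ is good and $|Z|\le CN$, we get
\begin{equation}\label{eq:crude}
\Big|\int_JZ(s)e^{-i\xi s}f(s)ds\Big|\lesssim|J|^{1/2}\qquad\text{for all }\xi\in\R,\ J\subset[0,\tau_0].
\end{equation}
Put $x_k=e^{-i\xi_k\tau}u_k$, so that
\[
\dot x_k=\tfrac{i\kappa}2\big(Ze^{-i\xi_k\tau}+\overline Ze^{i\xi_k\tau}x_k^2\big).
\]
By \eqref{eq:expansion}, we may apply \eqref{eq:crude} with $f$ a constant multiple of $\overline{x_k}^{\,2}$. So the increments of $x_k$ over $J$ are $\lesssim|\kappa||J|^{1/2}$. An integration by parts and \eqref{eq:crude} then give
\[
\Big|\int_0^{\tau_0}e^{i\xi_k\tau}\big(x_k(\tau)-x_k(0)\big)d\tau\Big|\lesssim\frac{|\kappa|}{1+|\xi_k|}.
\]
By admissibility, the sum of these bounds over $k$ is $\lesssim|\kappa|$. Another use of \eqref{eq:crude} shows that $|\int_0^{\tau_0}Z(\overline{u_0}-1)d\tau|\lesssim|\kappa|$. Therefore, with probability tending to one,
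\[
\frac{Y_N(\tau_0)}\kappa=\Re\int_0^{\tau_0}Z\overline{u_0}\,d\tau-\tau_0=\sum_{k\ne0}\int_0^{\tau_0}\cos\big(\theta_k(0)+\xi_k\tau\big)d\tau+o(1).
\]
As $\kappa\to0$, the last sum converges in law to the corresponding sum over a Poisson process of law $\mathbf P_{1/\pi}$. The limit has a strictly positive fourth cumulant, so it is not Gaussian. Weak limits of Gaussian laws are Gaussian. Hence $X^\sigma(\eta)(\tau_0)$ is not Gaussian when $|\kappa|$ is small.

The last assertion of the corollary follows because $m$ is bounded and tends to $0$ at infinity. \qed

\section{Conclusions and Future Work}\label{sec:conclusion}

We have identified the limit of \eqref{eq:model} on the collisional time scale, for every coupling strength and for all $\tau\geq 0$. It is an infinite deterministic system in which the nonresonant oscillators only renormalize the coupling. The Lenard--Balescu prediction describes its initial behavior.

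The same problem remains open for other phase lags, including the sine coupling below the synchronization threshold. The estimates of Section \ref{sec:stability} hold for complex $\kappa$ as long as the dielectric function does not vanish. What is missing is a substitute for stationarity in Section \ref{sec:equilibrium}. Our results also say nothing about Newtonian particles, whose frequencies evolve in time. Finally, it would be interesting to know whether $T^\sigma_\tau$ is mixing given the frequencies, and whether $X^\sigma$ is diffusive as $\tau\to\infty$.

\appendix
\section{Standard Facts Used in the Proofs}\label{app}

\subsection*{Iterated integrals}
We use \cite[Theorem 2.2.1]{Lyons} with $p=5/2$. Suppose that the first two iterated integrals of a $C^1$ path over every subinterval $J$ are bounded by $C(\lambda|J|)^{2/5}$ and $C(\lambda|J|)^{4/5}$. Then the $k$-th iterated integrals are bounded by $C^k(\lambda|J|)^{2k/5}/\Gamma(1+2k/5)$. For the planar path $r\mapsto\int^rU(s)e^{-i\xi s}ds$, the second iterated integrals are linear combinations of $W_J^2$, $A_J$ and their conjugates. Summing the Picard series for $G$ gives \eqref{eq:expansion}.

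\subsection*{Concentration}
Let $f$ be a real $\ell$-Lipschitz function on the $n$-torus, equipped with the uniform measure. Then $f$ deviates from its mean, or from its median, by more than $x$ with probability at most $Ce^{-cx^2/\ell^2}$. The constants do not depend on $n$; see \cite[Chapter 5]{Ledoux}.

\begin{lemma}\label{lem:typical}
Let $C_0$ be large.
\begin{enumerate}[label=(\roman*)]
\item Suppose $g(\omega)\le C(1+\omega^2)^{-1}$. Frequencies sampled from the Poisson process of intensity $g(\xi/N)$, or as in \ref{A2}, are admissible with probability $1-O(N^{-2})$. This remains true after a bounded shift or the addition of one point.
\item Fix admissible frequencies. Let $(u(\tau))_{\tau\in[-1,2]}$ satisfy $|\dot u_j|\le N^6$. Suppose that it is the union of at most two subfamilies, each uniform on its torus at every time. With probability at least $1-N^{-100}$, at all times $u(\tau)$ is generic and $|\kappa\sum_ju_j(\tau)|\le N^{1/2+\eps}$.
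\end{enumerate}
\end{lemma}

\begin{proof}
For (i), cut $\R$ into $O(N)$ intervals, each of intensity mass at most one. Apply Bernstein's inequality to the $O(N^2)$ unions of consecutive intervals. The tail bound on $g$ controls $\max_j|\xi_j|$.

For (ii), only $O(N^2)$ index sets have the form $\{j:\xi_j\in\Delta\}$. Each has at most $C(|\Delta|\wedge N+\log N)$ elements. Apply Hoeffding's inequality to each of them, at the times of a grid of mesh $N^{-8}$.
\end{proof}

\subsection*{The dielectric function}
The operator $1-\kappa L_t$ is the restriction of a causal convolution with symbol $1-\kappa m(\nu/N)$. For a regular pair, the reciprocal of $1-\kappa m$ is bounded by $b$ and holomorphic in the lower half-plane. So the inverse is causal and has norm at most $b$ on $L^2$. By the Paley--Wiener theorem \cite[Chapter 2, Theorem 4.1]{GLS}, the inverse is the identity plus convolution with an integrable kernel. The $L^1$ norm of this kernel does not depend on $N$ or on translations of $g$.

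Finally, $1/\sigma-\kappa=\kappa^2m/(1-\kappa m)$ belongs to the Hardy space $H^2$ of the lower half-plane. Its imaginary part on $\R$ is $\pi S/2$. The Kramers--Kronig relation therefore reads
\begin{equation}\label{eq:KK}
\pv\frac{S(\nu)}{\nu-\omega}d\nu=2\kappa-2\Re\frac1{\sigma(\omega)} .
\end{equation}

\end{document}
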